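\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\f}{\frac}
\newcommand{\bd}{\mathbf d}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sG}{\mathsf G}
\newcommand{\sh}{\mathsf h}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Blow-up for the non-resistive 2D MHD equations]
{Finite time blow-up in Sobolev spaces for the non-resistive 2D MHD equations on the half space}
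\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the viscous non-resistive 2D MHD equations can develop a singularity in finite time from data in $H^s$, for some $s>1$. There is no external force, and the result holds on the half space with the non-slip condition as well as on the whole plane. Without a background field the data can be arbitrarily small. The strain which drives the singularity changes its direction infinitely many times. At each reversal, weak pieces of the magnetic field fold each other into the strong pieces which drive the next stage.
\end{abstract}

\maketitle

{\small\textbf{AMS Subject Classifications:} 35B44; 35Q35; 76W05}

\section{Introduction}

We consider the incompressible MHD system with viscosity and without resistivity,
\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\p_tu-\Delta u+u\cdot\na u+\na P=B\cdot\na B,\qquad x\in\Om,\ t>0,\\
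\p_tB+u\cdot\na B=B\cdot\na u,\\
\dv u=\dv B=0,\qquad (u,B)|_{t=0}=(u_0,B_0).
\end{array}\right.
\end{equation}
Here $\Om$ is the half space $\{x_2>0\}$, with $u=0$ and $B_2=0$ on $\p\Om$, or the plane $\R^2$.

With resistivity, two dimensional solutions are global by Sermange and Temam \cite{ST}. Without it, Fefferman, McCormick, Robinson and Rodrigo \cite{FMRR} constructed local solutions on $\R^2$ for data in $H^s$, $s>1$; see \cite{CMRR} for the critical Besov space. This range is sharp, by the norm inflation of Chen, Nie and Ye \cite{CNY}; see also \cite{BGG}. Whether these local solutions can break down is the basic open question about \eqref{MHD}.

The known global results concern small perturbations of an equilibrium. Lin, Xu and Zhang \cite{LXZ} treated the uniform field $\mathbf e_1$, and conjectured that such a result is impossible without a background field. Their theorem was extended in \cite{RWXZ}, to a strip in \cite{RXZ}, and to all small $H^2$ perturbations in \cite{DPZ}. Jin, Kagei, Ren, Wang and Zhai \cite{JKRWZ} studied the stability and the decay rates on the half space. In the opposite direction, Dai and Yang \cite{DY} recently obtained blow-up for the ideal system in three dimensions, where there is no viscosity.

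We show that \eqref{MHD} is not globally well-posed in the scale $H^s$, $s>1$. Strong solutions are defined in Section \ref{sec:local}.

\begin{theorem}\label{main}
There is $s>1$ with the following property. Let $\mathbf e=0$ or $\mathbf e=\mathbf e_1$. There exist divergence free fields $u_0\in H^{s+1}(\Om)$ and $b_0\in H^s(\Om)$, compactly supported in $\Om$, such that the strong solution of \eqref{MHD} with $B_0=\mathbf e+b_0$ has a finite maximal time $T^*$, and
\[
\int_0^{T^*}\|\na u(t)\|_{L^\infty}\,dt=\infty .
\]
If $\mathbf e=0$, then $\|u_0\|_{H^{s+1}}+\|b_0\|_{H^s}$ can be taken arbitrarily small.
\end{theorem}

\begin{remark}
On $\R^2$ with $\mathbf e=0$, the solution of \cite{FMRR} therefore blows up, and the conjecture of \cite{LXZ} holds in $H^s$. With $\mathbf e=\mathbf e_1$, the smallness assumption in the stability theory cannot be removed at this regularity.
\end{remark}

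\begin{remark}
The exponent $s$ is close to $1$, and $b_0$ is smooth away from one point. We do not prove blow-up for $C^\infty$ data, or for the $H^3$ data of \cite{JKRWZ}.
\end{remark}

Let us explain the difficulty and the two ideas which overcome it. At small scales $u$ is the Stokes response to $B\otimes B$. A piece of field which has been stretched into a needle pointing at a particle $z$ stretches the fluid at $z$ in the same direction. Nested pieces, activated one after another, can thus accelerate the strain. The use of nested scales which interact through their linear flows comes from the work of Elgindi \cite{E} and of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} on the Euler equations. However, a loop with flux $\Phi$ and area $\mathcal A$ produces a strain of order at most $\Phi^2/\mathcal A$. This number is invariant under linear deformations, and for a round loop it is comparable to $\|\na B\|_{L^2}^2$. So one cannot expect the pieces of an $H^1$ datum to become strong by linear stretching. The solution has to manufacture them.

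The first idea is to \emph{print} them. While the fluid is strongly compressed in one direction, a weak row of tensions, which we call a comb, puts a tiny ripple on a thin flux ribbon next to it. When the compression is reversed, the ripple becomes a steep zigzag. One such operation gains nothing. Two in succession do, because the first one turns a stratified field, which is cheap in $H^1$, into a comb with very many teeth.

The second idea produces the reversals. A finite nested family of stresses can be arranged to follow a Liouville equation, whose explicit solution changes the stretching $e^\tau$ outside the family into $1/\cosh\tau$ inside it.

Section \ref{sec:stokes} contains the estimates for the Stokes velocity, and Section \ref{sec:data} the initial data. In Section \ref{sec:dormant} we show that the data remain almost undisturbed until they are needed. Printing is treated in Section \ref{sec:print} and the strain at $z$ in Section \ref{sec:strain}. Section \ref{sec:local} recalls the local theory and closes the argument.

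\smallskip
\noindent{\bf Notations.} We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. Vectors are identified with complex numbers, $f\wedge g=f_1g_2-f_2g_1$, and $F=B\cdot\na B$. The symbol $o(1)$ denotes a quantity which our choice of constants makes as small as we please.

\section{The Stokes part of the velocity}\label{sec:stokes}

\subsection{Solution formula}
Let $B$ be divergence free and compactly supported. With $\bd=x'-x$, the decaying solution of $-\Delta U+\na P=F$, $\dv U=0$, and its stream function are
\begin{equation}\label{U}
U[B]=\f1{4\pi}\int\RE\Big(\f{B(x')^2}{\bd^2}\Big)\bd\,dx',\qquad
\Psi[B]=\f1{4\pi}\int (B\wedge\bd)\RE\f{B(x')}{\bd}\,dx' .
\end{equation}
This follows by differentiating the Stokeslet $\f1{4\pi}(-\log|\bd|\,I+\bd\otimes\bd/|\bd|^2)$. Tong and Wei \cite{TW} use the corresponding formula for an elastic string. Along the particles of \eqref{MHD},
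\begin{equation}\label{tr}
D_tB=\na u\,B,\qquad D_tF=\na u\,F+\na^2u(B,B).
\end{equation}

\begin{lemma}
Let $2<p<\infty$ and $l>0$. Then $\|\na^2U\|_{L^p}\lesssim_p\|F\|_{L^p}$, and
\begin{align}
\|\na U\|_{L^\infty}&\lesssim_p l^{1-2/p}\|F\|_{L^p}\quad\text{if $B$ is supported in a strip of width $l$},\label{strip}\\
\|\na U\|_{L^\infty}&\lesssim_p\|B\|_{L^\infty}^2\log\big(2+l^{-1}\operatorname{diam}\operatorname{supp}B\big)+l^{1-2/p}\|F\|_{L^p},\label{log}\\
|U_2|&\lesssim\int\Big(|F|\f{|\bd_2|}{|\bd|}+\f{|B||B_2|}{|\bd|}\Big)dx'.\label{U2}
\end{align}
\end{lemma}
\begin{proof}
The first bound is the Calder\'on--Zygmund inequality, and \eqref{strip} is H\"older's inequality for the kernel $|\bd|^{-1}$. For \eqref{log}, cut the Stokeslet at the distance $l$ and integrate by parts in the outer piece. For \eqref{U2}, note that the off-diagonal entry of the Stokeslet is $O(|\bd_2|/|\bd|)$ and that $F_2=\dv(B_2B)$.
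\end{proof}

We shall use linear coordinates $x=z+\mathcal Ay$ with $|\det\mathcal A|=1$ and $|\mathcal Ay|^2\sim y_1^2/\nu+\nu y_2^2$. We write $b=\mathcal A^{-1}B$ and $v=\mathcal A^{-1}U$. The point of \eqref{U} is that the kernel is parallel to $\bd$, so that $v_i$ carries the factor $y_i'-y_i$. If the support lies in a rectangle with sides $l_1,l_2$ in these coordinates, integration gives
\begin{equation}\label{box}
|v_2|\lesssim\|B\|_{L^\infty}^2l_2,\qquad |v_1|\lesssim\|B\|_{L^\infty}^2\min\{l_1,\ \nu l_2\log(2+l_1/l_2)\}.
\end{equation}
The \emph{residual} of a velocity field is its difference with its first order Taylor polynomial at $z$. We denote by $E$ the gradient of the residual in the variable $x$. Let a source be located near $y'$, at the distance $\rho'$ from $z$, and put $g'=\rho'^{-2}\int|B|^2$. Let $y$ be at the distance $\rho$ from $z$, and at a distance $\gtrsim\max(\rho,\rho')$ from the source. Taylor's formula in \eqref{U} shows that the residual satisfies
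\begin{equation}\label{far}
|E|+\rho|\na E|\lesssim g'\min\Big(1,\f\rho{\rho'}\Big),\qquad
|v_i|\lesssim g'\min\Big(1,\f\rho{\rho'}\Big)\Big(|y_i|+\f\rho{\rho'}|y_i'|\Big).
\end{equation}
The condition on the distance holds for every $\nu$ if, for both $i=1$ and $i=2$, the larger of $|y_i|,|y_i'|$ is at least twice the smaller.

\subsection{The remainder}
Let $z(t)$ be the particle starting from $z_0=(0,2)$. We take $B=B^{\rm ex}+B^{\rm in}$. Initially $B^{\rm ex}$ is a fixed smooth field which vanishes for $|x-z_0|\le1$ and equals $\mathbf e$ outside a compact subset of $\Om$; it is zero if $\mathbf e=0$. The field $B^{\rm in}$ is supported very close to $z$. Fix a cut-off $\chi$ supported in $|x-z_0|\le1$ and equal to $1$ near $z_0$, and put
\begin{equation}\label{u0}
u=\na^\perp\big(\chi\Psi[B^{\rm in}]\big)+u^{\rm rem},\qquad u^{\rm rem}(0)=0 .
\end{equation}
This defines $u_0$.

\begin{lemma}\label{rem}
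Let $p\ge8$. There are $T_0,C>0$ such that, as long as $t\le T_0$ and $\|B^{\rm in}\|_{L^{2p}}\le1$,
\[
\|u^{\rm rem}\|_{L^p_tW^{2,p}}+\|\na u^{\rm rem}\|_{L^\infty_tC^{1/2}}\le C .
\]
\end{lemma}
\begin{proof}
Let $\sigma=B^{\rm in}\otimes B^{\rm in}$ and $u^S=u-u^{\rm rem}$. Then $\|u^S\|_{W^{1,p}}\lesssim1$. Since $\p_t\sigma=-\dv(u\sigma)+\na u\,\sigma+\sigma\na u^T$ and $\sigma\mapsto u^S$ has order $-1$, we have $\|\p_tu^S\|_{L^p}\lesssim\|u\|_{W^{1,p}}$. The remainder solves the evolutionary Stokes system with the force $-\p_tu^S-u\cdot\na u+B^{\rm ex}\cdot\na B^{\rm ex}$, plus bounded terms containing derivatives of $\chi$. On the support of $B^{\rm ex}$ the field $u^S$ is smooth, so $\|B^{\rm ex}-\mathbf e\|_{W^{1,p}}$ is controlled by $\|u^{\rm rem}\|_{L^1_tW^{2,p}}$. Maximal regularity \cite{GS} and a continuity argument give the claim for a short time. In that time $z$ stays in the set where $\chi=1$, at a fixed distance from $B^{\rm ex}$.
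\end{proof}

\section{The initial data}\label{sec:data}

\subsection{The path of the deformation}
The constants are chosen in the order
\[
\ka,\quad a,\quad(\delta,\varrho),\quad D_0,\quad\text{those of Proposition \ref{turn}},\quad a',\quad(\delta',\varrho'),\quad D_*,\quad J,\quad\sR_0,\quad\La_0 .
\]
The numbers $\ka,\delta,\varrho,\delta',\varrho'$ are small and the others are large, each in terms of all the preceding ones. Put $\gamma=\ka^8$, $p=\ka^{-9}$, $\eta=a^{-1/2}$ and $\La_{n+1}=\La_n^{1+\gamma}$. When $n$ is understood we write $\La=\La_n$ and
\[
\Ga=\La^{\ka^8}\ll Q=\La^{\ka^7}\ll Y=\La^{\ka^3}\ll Z=\La^{\ka^2}\ll\La^\ka\ll X=\La^{\sqrt\ka}.
\]
Constants $C$ in the exponents of these quantities are absolute, while $C_\ka$ may depend on $\ka$ but not on $J$. Let
\[
f_n=\mathbf e_2-\alpha_n\mathbf e_1\ \ (n\text{ even}),\qquad f_n=\mathbf e_1-\alpha_n\mathbf e_2\ \ (n\text{ odd}),\qquad\alpha_n=\La_n^{-\ka^3}.
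\]
Put $M=\na u(t,z)$ and $\dot A=MA$, with $A(0)$ close to $I$. The flow will compress $f_n$ until $|Af_n|^2\approx1/\La_n$, and then reverse. We call this moment the $n$-th \emph{turn}. Its coordinates are defined by
\[
x=z+y_1\mathbf a_1+y_2\mathbf a_2,\qquad\mathbf a_1=\La^{-1/2}Af_{n+1},\quad\mathbf a_2=\La^{1/2}Af_n,
\]
with a normalizing factor $1+o(1)$ which we suppress. Put
\[
\nu=\nu_n=|\mathbf a_2|^2,\qquad\xi=\xi_n=\mathbf a_1\cdot\mathbf a_2 .
\]
In the \emph{inward} phase $\nu$ decreases from $\La$, at a time $s_n$, to about $1$. In the \emph{outward} phase it increases. Note that $\nu_n\nu_{n+1}\approx\La_n\La_{n+1}$.

The turn is caused by a finite family of stresses, the $n$-th \emph{turning block}. The outward phase is driven by the $n$-th \emph{cascade}, whose members $j=0,1,\dots$ are activated when $\nu=D_j$, where
\[
D_{j+1}=(1+\delta_j)D_j,\qquad R_0=\sR_n,\qquad R_{j+1}=R_j+\mu_j,\qquad\mu_j=\delta_jR_j/a_j .
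\]
For $D_j\le D_*$ we take $(a_j,\delta_j,\varrho_j)=(a,\delta,\varrho)$. From the first index $j_*$ with $D_{j_*}>D_*$ on, we take $\delta_j=\delta'$, $\varrho_j=\varrho'$ and $a_j=\min\{a',a(R_j/R_{j_*})^\ka\}$. The cascade stops at the last $j$ with $D_j\le e^{-H_-}\La_n\La_{n+1}$, where $H_-$ comes from Proposition \ref{turn}. The rate $\sR_{n+1}$ is a parameter, within a fixed factor of the last $R_j$. Thus $\sR_n\to\infty$, $\sR_n\le\Ga$, and any fixed power of $e^{a_j}/(\delta_j\varrho_j)$ is at most $D_j^{\gamma/10}$.

For $t\ge s_n$ we also use the matrix $A^\circ$, with $A^\circ(s_n)=A(s_n)$. It is defined like $A$, but the contributions to $M$ of the $n$-th turning block and of everything inside it are omitted. After $s_n$, the $(n-1)$-th cascade is described by $A^\circ$. Let $t_n$ be the time at which $\nu_n$, computed from $A^\circ$, equals $e^{H_-}/2$, and put $\tau=\sR_n(t-t_n)-H_-$.

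We work under the following bootstrap assumptions. Here $\rho_j$ is the distance from $z$ at which the $j$-th member of the cascade is activated.
\begin{itemize}
\item[(A1)] $|\xi_n|\le5\eta$ on $[s_n,s_{n+1}]$, and the same holds for $A^\circ$ on $[s_n,t_n]$.
\item[(A2)] From $t_n$ until the cascade starts, $|\nu/\cosh\tau-1|\le\eta$. During the cascade $\dot\nu/\nu\sim R_j$ for $D_j\le\nu\le D_{j+1}$. In particular $|\dot\nu|/\nu\gtrsim\sR_n\nu^{-1/a}$ on $[s_n,t_n]$.
\item[(A3)] After the activation of $j$, the total remaining time is $O(a_j/R_j)$, and $|\na u|\lesssim R_j$ for $|x-z|\ge\sqrt{\varrho_j}\rho_j$.
\item[(A4)] In the region inside the last turning block which has started, the symmetric part of $\na u$ has norm at most $(\f12+C\eta)|\dot\nu|/\nu+C\sR_n/\nu$.
\end{itemize}
The estimates of Sections \ref{sec:dormant}--\ref{sec:strain} are proved together, by a continuity argument, for a finite part of the data. In proving each of them we may assume the others with larger constants. The constants in (A2) and (A3) will only multiply $o(1)$ terms.

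\subsection{Levels}
A \emph{level} at the turn $n$ has parameters $w,D,N,\beta$, where $N$ is an integer. We put
\[
\ep=N/D,\qquad W=w/\ep,\qquad q=N^2/D .
\]
It consists of a \emph{target} and a \emph{comb}. The target occupies the \emph{layers} $[\mathsf p,\mathsf p+1]Dw\times[i,i+1]w$, for $i$ in a set of well separated integers with $1\le|i|\le m$. Unless stated otherwise there is one layer and $\mathsf p=i=m=1$. We say that the level is \emph{ready}, with constant $K$, if the following holds at the time $s_n$.
\begin{itemize}
\item[(T)] The target lies in the layers, enlarged by a tenth of their sides. It satisfies $|B|\le K\beta\nu^{-1/2}$ and $\|F\|_{L^p}\le K\beta^2\ep W^{-1}\nu^{-1/2}(mDw^2)^{1/p}$. On each layer $\int b_1^2\ge K^{-1}\beta^2Dw^2$.
\item[(C)] The comb has \emph{teeth} in $[k-\f1{32},k+\f5{32}]W\times[\f12,3]W$, for the integers $k$ with $k/N\in[\mathsf p-\f12,\mathsf p+\f32]$. Each tooth has $\nu\int|B|^2\le Kc_0\sR_nwW$. If $k/N\in[\mathsf p-\f14,\mathsf p+\f54]$, it has $\int b_1^2\ge K^{-1}c_0\sR_nwW$. Moreover $|B|^2\le\sR_n\ep D^{10\ka}/\nu$ and $\|F\|_{L^p}\le D^{C_\ka}\sR_nw^{2/p-1}\nu^{-1/2}$.
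\end{itemize}
Here $c_0$ is a small constant depending on $K$. We shall prove that after the turn the target carries a field with $b_2\sim\ep\beta$ in the mean.

The $j$-th member of the cascade is a level with $D=D_j$ and $\beta^2q=\mu_j$. We call it \emph{early} if $D_j\le\La^\ka$. For early levels we take $q\sim D^\gamma$. All other levels, including those introduced below, are called \emph{regular}. For them we take $q\sim Z$ if $D\le\La^{3/2}$, and $q\sim Q$ otherwise.

The target and the comb of an early level, and the stresses of a turning block, are themselves printed at the preceding turn. The coordinates of the turns $n$ and $n+1$ differ by an exchange of the axes, a hyperbolic dilation by $\sqrt{\La_n\La_{n+1}}$, and a negligible shear. Hence a rectangle with sides $l_1,l_2$ at the turn $n+1$ is a layer at the turn $n$, with $D=\La_n\La_{n+1}l_2/l_1$. A level on this layer prints a field with $b_1^2\sim\beta^2\ep^2\La_n\La_{n+1}$ in the new coordinates, and we choose $\beta$ to obtain the required size. An early comb is printed on the layers $[k,k+\f18]W\times[1,2]W$ by a single level. A stress of the turning block is printed on one layer, with $|\mathsf p|$ and $|i|$ large constants. We call these regular levels \emph{auxiliary}. All regular levels at the turn $n$ satisfy
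\begin{equation}\label{reg}
\La^\ka\le D\le\Ga^C\La^2,\qquad m\le\La^\ka,\qquad m\beta^2\le\Ga^C/q,
\end{equation}
and the auxiliary ones have $D\ge\La^{2-2\ka}$.

We now fix the scales. Divide each cascade into \emph{groups} of consecutive levels, all early or all regular, in which $w_{j+1}=\varrho_jw_j$ and $w$ varies by a factor at most $\Ga$. Each stress of a turning block is a group by itself. A group includes everything used to print it, and has \emph{generation} $n$ if its regular levels belong to the turn $n$. The groups are nested in the order of their use. The scale $\ell$ of a group of generation $n$ is $\La_n^{-J}$ times that of the preceding group. Each generation contains a bounded number of groups.

We take $\varrho,\varrho'$ and the $w_j$ to be powers of $100$. By adjusting $N$ within a fixed factor we arrange that $W_j\in10\cdot100^{\mathbb Z}$ for early levels, and that the numbers $W$ of the regular levels in a group differ pairwise by a factor at least $10$. One checks from the definitions that the latter numbers agree up to a factor $\Ga^C$.

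A group of generation $n$ stays at distances between $\La^{-C_\ka}\ell$ and $\La^{C_\ka}\ell$ from $z$, because $\int|M|\,dt\le C_\ka\log\La$ during its use. By \eqref{far} and Lemma \ref{rem}, it feels the outer groups and $u^{\rm rem}$ only through $M$. It feels the deeper groups only through their contribution to $M$, which appears in the residual. The errors are $O(\La^{-J/3})$ in $L^1_tW^{2,p}$, in the unit of length $\ell$, and will not be mentioned again. Since $|B|^2\le\Ga^C$ on the group, the hypothesis of Lemma \ref{rem} holds.

\subsection{The data of a regular level}
Write $A^{-1}(x-z)=\zeta_1f_{n+1}+\zeta_2f_n$, and let $\tilde\zeta_2$ be the coefficient of $f_n$ in the basis $(f_{n-1},f_n)$. Choose the unit of length so that a layer has thickness $1$. Its length, the period of the comb and the height of the comb are then
\[
L=D/\La,\qquad l=L/N,\qquad\sh=\La l .
\]
Put $P=Z^{2/3}$, $r=\La Z^{-6}$ and $\theta=Z^{-5}$. The level is produced from three \emph{objects}, which we define at $t=0$ by their flux functions.

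The target $\sT$ has $\psi_\sT=\beta\La^{-1/2}l_\sT\chi_\sT\sin(\zeta_2/l_\sT)$, where $l_\sT=\min(L,1)$ and $\chi_\sT$ is a bump function on the layers.

The future comb $\sS$ is a row of straight ribbons parallel to $f_n$:
\[
\psi_\sS=b_\sS\,l\,\chi_\sS\,\varphi(\zeta_1/l),\qquad b_\sS^2=\f{c_0\sR_n}{\La P^2rl}.
\]
Here $\varphi$ is a periodic bump supported in $[0,\f18]+\mathbb Z$. The function $\chi_\sS$ is a bump on the parallelogram $\zeta_1/L\in[\mathsf p-\f12,\mathsf p+\f32]$, $|\tilde\zeta_2-\f32\sh-\theta\zeta_1|\le rl$.

The third object $\sG$ is a comb for $\sS$ at the turn $n-1$:
\[
\psi_\sG=b_\sG\,\f lP\,\chi_\sG\,\varphi(P\zeta_1/l)\varphi(P\tilde\zeta_2/l),\qquad b_\sG^2=\f{c_0\sR_{n-1}P}{\La_{n-1}^2}.
\]
To define its support, take the segment of the line $\tilde\zeta_2=\f32\sh+\theta\zeta_1$ whose range in $\tilde\zeta_2$ exceeds that of $\sS$ by $rl$ at both ends. Translate it by $\lambda f_{n-1}$, $1\le\lambda P/(\La_{n-1}l)\le2$. Then $\chi_\sG$ is a bump on the resulting parallelogram.

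Since $N\le Q\La$, the ranges of $\sS$ and $\sG$ in $\tilde\zeta_2$ have length at most $Z^{-4}\sh$. The quantity $\|\na B\|_{L^2}^2$ is scale invariant, and for the three objects it is bounded respectively by constant multiples of
\begin{equation}\label{cost}
m\beta^2\max\Big(\f1D,\f D{\La^2}\Big)\le\f{\Ga^C}q,\qquad Nrb_\sS^2\le\f{\Ga q}{P^2},\qquad\La\cdot P\La Z^{-4}\cdot b_\sG^2\le\f{\Ga^CP^2}{Z^4}.
\end{equation}
All three bounds are at most $Q^{-1/2}$. Generation $n$ contains $O(\log\La_n)$ objects, and all their length scales exceed $\La_n^{-C_*}$, for a constant $C_*$. By interpolation its squared $H^s$ norm is at most $\La_n^{2C_*(s-1)-\ka^7/3}$. Hence \emph{the data converge in $H^s$ if $s-1<\ka^7/(6C_*)$}, uniformly in all parameters.

The construction starts at $t=0=s_1$, in the middle of the $0$-th cascade. We keep only its members with $D_j\ge\La_0$, give them the constants $(a',\delta',\varrho')$, and start the rates $R_j$ at $\sR_0$. Whatever should have been printed at a turn $n\le0$ is prescribed directly, as a smooth field with the bounds of Section \ref{sec:print}. A target, for instance, gets the flux function $\ep\beta W\chi_\sT\sin(y_1/W)$. Outside all groups we place finitely many weak, very thin, nested loops along the $f_0$ axis, whose strains at $z$ add up to $\sR_0/2$. Step 1 of Proposition \ref{cascade} applies to them and shows that this strain stays constant up to an error $\sR_0/a'$. These modifications concern finitely many smooth objects, and all of them are small in $L^4$.

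\section{The estimates before printing}\label{sec:dormant}

\begin{proposition}\label{dormant}
Consider a group of generation $n$.

{\rm(i)} The objects $\sS,\sG$ until the time $s_{n-1}$, and $\sT$ until $s_n$, move in the coordinates $\zeta$ by $o(l/P)$ and by $o(l_\sT)$ respectively. Their fields $A^{-1}B$ change by $o(1)$ times their supremum. For $\sS$ and $\sT$, the $L^p$ norm of $A^{-1}F$ stays below a constant times its initial bound, which is $b_\sS^2/(rl)$, respectively $\beta^2/(\La L)$, times the area to the power $1/p$.

{\rm(ii)} Until $s_n$, the contributions of the group to $M$ and to $A^{-1}MA$ are at most $\La^{-1}Z^{-9/10}$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Bounds for the kernel.

On $[s_k,s_{k+1}]$, (A1) gives $|A\bd|\sim\sqrt\lambda\,(|\bd\wedge f_k|+|\bd|/\lambda)$ with $1\lesssim\lambda\lesssim\La_k$. In the coordinates $\zeta$, the kernel of $\Psi$ is $(b\wedge\bd)\RE(Ab/A\bd)$. Therefore
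\begin{equation}\label{chord}
|\Psi|\lesssim\|b\|_{L^\infty}^2\,\mathsf d\,\mathsf c\,\log\La,
\end{equation}
where $\mathsf d$ is the largest distance to the source and $\mathsf c$ is its longest chord parallel to $f_k$. Formula \eqref{U} is invariant under linear changes of the coordinates $\zeta$, so \eqref{chord} also holds after an anisotropic rescaling, with $\mathsf c$ replaced by $\mathsf d$. Each derivative of the kernel along $f_k$ gains a factor $|\bd|^{-1}$.

We say that a source is \emph{clear} of a set if $|\bd\wedge f_k|+|\bd|/\lambda\ge Y^{-2}|\bd|$ between them. Then $|\na^j\Psi|\lesssim_j Y^{2j+2}|\bd|^{-j}\int|b|^2$. If $\La_k\le Y$, everything is clear, and \eqref{chord} holds with $\mathsf d\mathsf c$ replaced by $Y$ times the area. Otherwise $1/Y\le\alpha_k\le\La^{-\ka^6}$. For $k\le n-1$ the form $|\zeta\wedge f_k|$ is then comparable to $|\zeta_1+c\alpha_k\zeta_2|$ if $k\equiv n$ modulo $2$, and to $|\zeta_2+c\alpha_k\zeta_1|$ otherwise, where $\f12\le c\le2$.

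All objects are clear of $z$, and distinct targets are clear of each other. The energies $\int|b|^2$ of $\sS$ and $\sG$ are at most $X^Cl^2$, also during the first printing (Proposition \ref{first}). So they contribute $X^C\La^{-2}$ to $M$ and to $A^{-1}MA$. A target contributes $Y^Cm\beta^2\min(L,1/L)/\La$. By \eqref{reg} and the choice of $q$, this proves (ii).

By (ii) we may replace $A$ with the matrix generated by the outer groups and $u^{\rm rem}$ alone. This changes $\zeta$ by $\La^{-1}Z^{-9/10}|\zeta|$, which is within the tolerances in (i), and it changes $|A\bd|$ by a bounded factor. The group now moves only by its own velocity, minus the value of that velocity at $z$.

{\bf Step 2.} A class of functions.

Put $\varsigma=\sh/X^2$. On each object we consider finite sums $\sum_{\mathbf k}c_{\mathbf k}e^{2\pi i\mathbf k\cdot\vartheta}$. The phases $\vartheta$, and the scales on which the amplitudes $c_{\mathbf k}$ are smooth in $\zeta_1$ and $\zeta_2$, are as follows:
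\[
\begin{array}{lll}
\sT:&\text{no phase},&\big(\min(L/Z,\varsigma),\ l_\sT/Z\big);\\
\sS:&\zeta_1/l,&\big(\min(L,\varsigma),\ \varsigma\big);\\
\sG:&(\zeta_1,\tilde\zeta_2)P/l,&(\varsigma,\varsigma).
\end{array}
\]
Sizes are measured relative to the supremum of the initial flux function, with any fixed number of derivatives. We take $\varphi$ smooth and allow rapidly decreasing series in $\mathbf k$. The modes with $|\mathbf k|\ge\La^{\ka^7}$ are then $O(\La^{-\infty})$ and are discarded. We claim that for $t\le s_{n-1}$ the transport term, which is cubic in the flux functions, preserves this class up to errors $O(\La^{-\infty})$. On the three types of objects it gains the factors
\begin{equation}\label{gain}
\sT:\ Z^C/D+X^C\La^{-1/2},\qquad\sS:\ X^C\La^{-1/2},\qquad\sG:\ Z^{-1}.
\end{equation}

First consider the action of an object on itself. Convolution preserves the phases and commutes with derivatives of the amplitudes, so we only need a bound for $\Psi$. Apply \eqref{chord} after rescaling the finest scales to $1$. For $\sG$ we have $\mathsf d\le QP\La$ and $\mathsf c\le YP\La Z^{-4}$, so the gain is $b_\sG^2\mathsf d\mathsf c\log\La\le Z^{-1}$. For $\sS$ we have $\mathsf d\le X^CN$, and the gain is $X^Cb_\sS^2(l/\varsigma)N^2\le X^CN/\La^2$. For $\sT$ with $L\ge1$ the gain is $X^C/\La$. For $\sT$ with $L<1$ we have $\mathsf d\le Z/L$ and $\mathsf c\le YZ$, and the gain is $Z^C/D$.

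The action of a target on another one is clear, and gains $X^C/\La$. In the remaining cases the distance is at least $\varsigma$, and we claim that
\begin{equation}\label{slow}
|\na^j\Psi|\lesssim_jX^Cl^2\varsigma^{-j}.
\end{equation}
Call the group \emph{long} if $L\ge\sh/X$ for one of its levels. Then all its scales of the form $\min(\cdot,\varsigma)$ equal $\varsigma$, up to a factor $\Ga^C$ which we absorb by taking the least $\varsigma$ of the group. There are three cases.

(a) The source is $\sG$, or it is $\sS$ in a long group. Since $k\le n-2$, every nonzero mode has a derivative at least $1/(CYl)$ along $f_k$. Integration by parts along $f_k$ gains $X^C/\La$ each time, so these modes are negligible. On the zero mode all derivatives can be put on the source.

(b) The source is $\sS$ and $k\not\equiv n$, or it is $\sT$ in a long group and $k\equiv n$. The source is then smooth on the scale $\varsigma$ in a direction transversal to $f_k$. We put the derivatives in this direction on the source, and those along $f_k$ on the kernel.

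In both cases \eqref{chord} gives \eqref{slow}.

(c) In all other cases the source is clear. Indeed, for $k\not\equiv n$ the heights $\zeta_2$ separate $\sT$ from $\sS$ and $\sG$, because $\alpha_kL\ll\sh$. For $k\equiv n$ in a group which is not long, the form $\zeta_1+c\alpha_k\zeta_2$ is $o(\alpha_k\sh)$ on $\sT$ and is about $\f32c\alpha_k\sh$ on $\sS$. On $\sG$ it is larger than on $\sS$ by at least $\sh/(\Ga P)$. Different levels have different $\sh$.

By \eqref{slow} these velocities are at most $X^Cl/\La$, while all scales exceed $l/X$. Finally, the velocity at $z$ is at most $X^C\La^{-1/2}l$. This proves \eqref{gain}.

{\bf Step 3.} The approximate solution.

Perform a fixed number of Picard iterations in this class. Each of them gains $Z^{-1}$, so we obtain a solution up to an error $\La^{-J}$ in $C^4$, in the unit $\ell$. By \eqref{gain} it has the properties in (i). Let $\bar u$ be its velocity, and let $\bar B$ be the initial field transported exactly by $\bar u$. Then $\bar B$ differs from the iterate by $\La^{C_\ka-J}$. As in Grenier's method \cite{G}, it remains to prove stability with a loss $\La^{C_\ka}$.

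{\bf Step 4.} Stability.

Both fields satisfy $|B|^2\le Q^{-1/2}$. The true field has $\|\na B\|_{L^p}\le\La^{C_\ka}$, because
\[
\f d{dt}\|\na B\|_{L^p}\lesssim_p\big(\|\na u\|_{L^\infty}+\|B\|_{L^\infty}^2\big)\|\na B\|_{L^p}+\La^{-J/4},
\]
in the integrated sense, with all norms taken on the group. Cut off the error velocity near $z$ and far away, which does not affect the motion of the group. Let $\Phi$ be the true flow composed with the inverse of the flow of $\bar u$, both centered at $z$, and put $\Theta=\|\na\Phi-I\|_{L^\infty}$. Then $B\circ\Phi=\na\Phi\,\bar B$.

Split the singular integral for $\na U$ at the distance $\La^{-4J}$. Up to a negligible error, the inner part is a constant matrix applied to $B\otimes B$, by the H\"older bounds. In the outer part we change variables by $\Phi$, which changes the kernel by $O(\Theta|\bd|^{-2})$. Hence
\[
\|\na u\circ\Phi-\na\bar u\|_{L^\infty}\lesssim_J\|B\|_{L^\infty}^2\log\La\cdot\Theta+\La^{C_\ka-J/3}.
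\]
Since $\int\|\na\bar u\|_{L^\infty}\le C_\ka\log\La$, Gronwall's inequality gives $\Theta\le\La^{C_\ka-J/3}$. Next we estimate $\na(B-\bar B)$ in $L^p$. The terms of top order have the same coefficients as above. The other terms are bounded by $\La^{C_\ka}$ times the norms of $B-\bar B$ and $\na(u-\bar u)$ in $L^\infty$, which we have just estimated. So $B-\bar B$ is negligible in $W^{1,p}$, and (i) follows up to the time $s_{n-1}$.

On $[s_{n-1},s_n]$ we repeat the argument for the targets alone. The objects $\sS$ and $\sG$ are clear of them, so their actual stream functions satisfy \eqref{slow} and can be treated as given.
\end{proof}

\section{The printing}\label{sec:print}

In this section the unit of time is $1/\sR$, where $\sR$ is the rate of the turn under consideration. By (A2), integrals in $t$ are bounded by integrals in $d\nu/\nu$, with an additional weight $\nu^{1/a}$ in the inward phase. Put $\Pi=\nu^{-1/2}$ in the inward phase and $\Pi=\nu^{1/2}$ in the outward phase. By (A1), $|A(t)A(t')^{-1}|\lesssim\Pi(t)/\Pi(t')$ for $t'\le t$.

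\subsection{The action of a comb}
In the coordinates of the turn, \eqref{tr} gives
\begin{equation}\label{ode}
|\dot b_1|\lesssim|E|(|b_1|+\nu|b_2|),\qquad|\dot b_2|\lesssim|E|(|b_1|/\nu+|b_2|).
\end{equation}
Suppose that $|B|\le\beta\nu^{-1/2}$ initially, that $\int|E|\,dt=o(1)$, and that $\int|E|\nu^{-1}dt\lesssim\bar\ep$, where $\bar\ep\La\ge1$. It follows that
\begin{equation}\label{size}
|B|^2\lesssim\beta^2\fe(\bar\ep),\qquad\fe(\bar\ep)=\begin{cases}\nu^{-1}&\text{inward},\\ \nu^{-1}+\bar\ep^2\nu&\text{outward}.\end{cases}
\end{equation}
Moreover $b_1$ changes by $o(\beta)$ until the turn is over.

\begin{lemma}\label{row}
Suppose that a comb satisfies {\rm(C)} initially, that its particles move by $o(W)$, and that \eqref{size} holds on it with $\bar\ep^2\nu=o(1)$ in the outward phase. Write $\fe=\fe(\bar\ep)$. Then its velocity satisfies, on the target,
\begin{equation}\label{rowb}
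|v_2|\lesssim Kc_0w\fe,\qquad|\na U|\lesssim Kc_0\ep\fe,\qquad|\na^2U|\lesssim\f{Kc_0\ep\fe}{W\sqrt\nu}.
\end{equation}
Suppose also that the target satisfies {\rm(T)}, that it moves by $o(W)$ while $\tau$ is bounded, and that the rest $E'$ of the residual gradient on it satisfies
\begin{equation}\label{need}
\int|E'|\,dt=o(1),\qquad\int|E'|\nu^{-1}dt=o(\ep).
\end{equation}
Then \eqref{size} holds on the target with $\bar\ep=\ep$. Once $\nu$ is large in the outward phase, each layer has $\int b_2^2\ge K'^{-1}\ep^2\beta^2Dw^2$, where $K'$ depends only on $K$.
\end{lemma}

\begin{proof}
The bounds \eqref{rowb} follow by summing \eqref{U} over the teeth, which are at the squared distances $\sim W^2(k^2/\nu+\nu)$ from a given point. Together with \eqref{need} they give \eqref{size}.

For bounded $\tau$ we have $\nu\approx\cosh\tau$ and $\xi=o(1)$, and the field of the comb is horizontal up to $o(1)$. The other times contribute $o(\ep)$ to $\int\p_1v_2\,dt$. The thickness of a layer is $o(W)$. So \eqref{U} and \eqref{ode} give $b_2=c_0\ep\,b_1V'(y_1/W)+o(\ep\beta)$, where $b_1$ is evaluated at the turn and
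\[
V(x)=\f1{4\pi}\int_\R\int h\,\RE\f1{(x'-x+ih\cosh\tau)^2}\,d\mathfrak m(x',h)\,d\tau .
\]
Here $\mathfrak m$ is a positive measure on the sets $[k-\f1{16},k+\f3{16}]\times[\f14,4]$, and each of them has mass between $1/(2K)$ and $2K$. We may extend $\mathfrak m$ to all $k\in\mathbb Z$, which changes $V'$ by $o(1)$.

These functions $V$ are real analytic and form a compact family in $C^2_{\rm loc}$. None of them is constant. Indeed, the Fourier transform of $\RE(x+i\lambda)^{-2}$ is $-\pi|k|e^{-\lambda|k|}$, and $\cos2\pi(x'-\f1{16})\ge2^{-1/2}$ on the support of $\mathfrak m$. So the averages of $V(x)\cos2\pi(x-\f1{16})$ over long intervals are negative and bounded away from zero. By compactness, the set $\{|V'|<c\}$ has arbitrarily small measure in every period when $c$ is small. By (T), $|b_1|\gtrsim_K\beta$ on a fixed fraction of each layer. The lower bound follows.
\end{proof}

We choose $c_0$ so small that, by \eqref{rowb}, the comb displaces the target vertically by less than $w/100$. We also need to propagate $F$. By \eqref{tr},
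\begin{equation}\label{Fprop}
\f{\|F(t)\|_{L^p}}{\Pi(t)}\lesssim\f{\|F(s_n)\|_{L^p}}{\Pi(s_n)}+\int\f{\|B\|_{L^\infty}^2\|\na^2u\|_{L^p}}\Pi\,dt',
\end{equation}
with the norms taken on the object. The object's own part of $\na^2u$ is absorbed when $\int\|B\|_{L^\infty}^2dt=o(1)$. By \eqref{size} and \eqref{rowb}, the comb contributes $O(\beta^2\ep/W)$ times the area to the power $1/p$.

\subsection{The first printing}

\begin{proposition}\label{first}
Every regular level is ready at the time $s_n$, with an absolute constant $K$ and with $\sS$ as its comb. At that time $\sG$ has moved by $o(l)$ in $\zeta_1$ and $\tilde\zeta_2$, and $|b|^2\le\Ga^CZ^2\La^{-2}$ on it.
\end{proposition}

\begin{proof}
Condition (T) follows from Proposition \ref{dormant}. To obtain (C), we work on $[s_{n-1},s_n]$ in the coordinates of the turn $n-1$. There $\sG$ is a comb and the ribbons of $\sS$ are the layers of a target. We denote their parameters by $w,W,\ep,\beta$, so that
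\[
\ep\sim P/\La_{n-1},\qquad\beta^2\le\Ga^C\La b_\sS^2\le Z^6/N .
\]
Note that $N\ge\La^{\ka/2}$ exceeds every fixed power of $Z$, and that $\nu\lesssim\La_{n-1}$.

The two rows have a common slope at most $Z^6/\La$. This matters in \eqref{rowb} only when $\nu\ge\La Z^{-6}$, where it costs a factor $Z^C$ and $\fe\le Z^C/\La$. So Lemma \ref{row} applies to each ribbon.

All other objects are clear of $\sS$ and $\sG$. By Section \ref{sec:dormant} they contribute $O(\La^{-1}Z^{-9/10})=o(\ep/\Ga^C)$ to $E$, and displacements $o(l/P)$ in $\zeta$. Their second derivatives are negligible in \eqref{Fprop}.

By Proposition \ref{dormant} and \eqref{Fprop}, $\|F\|_{L^p}\le Z^C\beta^2\ep W^{-1}\Pi\,|\sS|^{1/p}$ on $\sS$. This object lies in a strip of width $O(W\sqrt\nu)$ in the variable $x$. So \eqref{strip} gives
\[
\|\na U[\sS]\|_{L^\infty}\le Z^C\beta^2\ep\,\Pi\sqrt\nu,
\]
which satisfies \eqref{need}. For the vertical velocity of $\sS$ we use \eqref{U2} when $\nu\le Z^{10}$, and obtain $Z^C\beta^2\ep W=Z^C\beta^2w$. When $\nu\ge Z^{10}$ we use \eqref{box}, and obtain $\beta^2Nw\,\fe(\ep)\lesssim Z^6w\,\fe(\ep)$. The resulting displacement is $o(w)$. The horizontal displacements are $o(W)$, by \eqref{box} and \eqref{U}.

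On $\sG$ we have $|B|^2\le\Ga^C\ep/\nu$ initially, and \eqref{Fprop} gives a polynomial bound for $F$. By \eqref{log}, \eqref{size} holds on $\sG$ with $\bar\ep=\Ga^C\ep$. By \eqref{box} and the preceding bounds its particles move by $o(W)$, and in fact by $Z^C\ep W$. This gives the bound on its field. It also shows that $\sG$ stays in the same region at the turn $n$, up to a displacement $Z^Cl$ in $\zeta_1$, which is all that we use of the assertion on its position.

Lemma \ref{row} now shows that at the time $s_n$ each ribbon of $\sS$ carries a field along $f_{n-1}$ of size $Pb_\sS$, as an upper bound and in the mean. By the choice of $b_\sS$ this is (C), with $\nu|B|^2\lesssim\sR_nZ^6N/D$. The heights $\zeta_2$ are close to $\f32\sh$, because $\alpha_{n-1}L\ll\sh$.
\end{proof}

In the statement of Proposition \ref{first}, the position of $\sG$ is thus to be understood as follows: it moves by $o(l)$ in $\tilde\zeta_2$, and by at most $Z^Cl$ in $\zeta_1$. At the turn $n$ it lies in $|y_1|\ge Dw/4$, at the height of $\sS$, and has thickness $O(Z^{-4}W)$. Its energy per unit length is therefore smaller by a factor $Z^{-1}$ than that of any comb in the group. We regard $\sG$ as a part of the comb of its level. Then \eqref{rowb} shows that its direct action on all targets and combs of the group is an $o(1)$ fraction of the action of a comb on its own target.

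\subsection{The second printing}

\begin{proposition}\label{second}
Let a level at the turn $n$ be ready with constant $K$. Follow it from $s_n$ until its activation if it belongs to the cascade, and until $s_{n+1}$ if it is auxiliary. Then its target moves by at most $w/50$ in $y_2$ and by $o(Dw)$ in $y_1$, and
\begin{equation}\label{out}
|B|^2\lesssim_K\beta^2\fe(\ep),\qquad\|F\|_{L^p}\lesssim_K\beta^2\ep W^{-1}\Pi\,(mDw^2)^{1/p}.
\end{equation}
At the end, $\int b_2^2\ge K'^{-1}\ep^2\beta^2Dw^2$ on each layer.
\end{proposition}

For auxiliary levels the conclusion says exactly that the early levels of the turn $n+1$ are ready. Every object passes through at most three printings, so all the constants $K$ are absolute.

\begin{proof}
We follow the comb until $\nu=N$ in the outward phase, or until $s_{n+1}$ for an auxiliary level. Afterwards we call it \emph{used}. We have $m\beta^2\le D^{-\gamma/2}$ for all levels.

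{\bf Step 1.} The interaction within a level.

By \eqref{strip} and \eqref{out}, the target produces everywhere a gradient
\begin{equation}\label{self}
\|\na U\|_{L^\infty}\lesssim_pm\beta^2\ep^2\,\Pi\sqrt\nu\,(D/\nu)^{1/p}.
\end{equation}
For $m=1$ its integral up to $\nu=D$ is $O_p(\delta_j/a_j)$, since $\beta^2\ep^2D=\mu_j$. Note that there is no logarithmic loss. Its integral against $\nu^{-1}$ is $O(m\beta^2\ep^2D^{1/p})=o(\ep)$. Thus \eqref{need} holds. Likewise $\int m\|B\|_{L^\infty}^2dt=o(1)$. By \eqref{box}, the target displaces itself by $o(w)$ vertically and $o(Dw)$ horizontally, and it displaces the comb by $o(W)$.

On the comb, \eqref{Fprop} bounds $F/\Pi$ polynomially in $D$. So \eqref{log} loses only $\log(2+\nu D)$, and \eqref{size} holds with $\bar\ep=\ep D^{C\ka}$. For $\nu\le N$ we have $\bar\ep^2\nu\le D^{-1/3}$. By \eqref{box}, the comb displaces its teeth by $o(W)$, and it displaces the target horizontally by $o(W)$ as well.

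{\bf Step 2.} The other levels.

We mark the parameters of a source by a prime, and put $\Theta'=|y_1'/y_2'|$. By the choice of the $w_j$ and $W_j$, the estimate \eqref{far} applies to targets and teeth of different levels. It also bounds the Taylor polynomials at $z$ of the level's own objects.

Consider a level $j$ of the cascade. The levels $j'<j-\log D_j$ are negligible, because $\rho/\rho'\le D_j^C\varrho^{\,j-j'}$ for all their objects. For the other levels $D'\ge D^{1-\gamma/10}$, and summing a negative power of $D'$ over them costs at most $D^{\gamma/5}$. On a target, and on a target or a comb respectively, \eqref{far} gives
\begin{equation}\label{disp}
\f{|v_2|}w\lesssim g'\Big(1+\f{\nu+D}{\nu+\Theta'}\Big),\qquad\f{|v_1|}W\lesssim g'\big(N+\min(\nu,\Theta')\big).
\end{equation}
On a comb the first bound holds for $|v_2|/W$. The sources are as follows.

(a) The horizontal field of a target has $\Theta'\sim D'$ and $g'\lesssim\beta'^2D'/(D'^2+\nu^2)$. It contributes $O(D^{-1+\gamma})$ to $\int|E|$ and to the vertical displacements, which is enough for \eqref{need}. Its largest effect is the term $\beta'^2\min(\nu/D',D'/\nu)$ in $|v_1|/W$, whose sum has integral $O(D^{-\gamma/5})$.

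(b) A comb which is not yet used has $\Theta'\gtrsim N'$ and $g'\lesssim D'^{-1+C\ka}\min(1,N'/\nu)$. It contributes $O(D^{-1+C\ka})$ to $\int|E|$, and $O(D^{-1/3})$ to the integrals of \eqref{disp}.

(c) In the outward phase the vertical field of a target has $g'\lesssim\mu'(\nu/D')^2$. The sum over $j'\ge j$ is $O((R_j/a_j)(\nu/D_j)^2)$. It therefore contributes $O(1/a_j)$ to $\int|E|$ and to the relative displacements of the target, and $O(1/D)$ to $\int|E|\nu^{-1}$. While $\nu\le N$ it displaces the comb by $O(D^{-1/3}W)$. For $j'<j$ we keep the factor $\rho/\rho'\lesssim\varrho_j^{\,j-j'}D/D'$ in \eqref{far}, and the sum is smaller still. We have written $\varrho_j^{\,j-j'}$ for the product of the ratios $\varrho_i$, $j'\le i<j$.

(d) A target $j'<j$ which is already activated is deformed by a factor at most $e^{Ca_{j'}}$, by (A3). So $g'\le e^{Ca_{j'}}\mu_{j'}$, and it acts for a time $O(a_{j'}/R_{j'})$. The same factor $\rho/\rho'$ makes its total effect $O(e^{Ca_j}\varrho_j)$, and $O(1/D)$ in $\int|E|\nu^{-1}$.

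(e) Used combs are treated in Step 3. They have $|E|\le D'^{-4/3}\min(\nu,D')$. Hence they contribute $O(D^{-1/4})$ to the relative displacements and satisfy \eqref{need}.

(f) The groups of later generations contribute a linear field, bounded in Proposition \ref{dormant}(ii). This is small enough for all the estimates above.

For auxiliary levels, as sources or as receivers, the different sizes in a group cost a factor $\La^{C\ka}$. They are followed only while $\nu\lesssim\La\le D^{3/5}$, where each of the bounds above has a factor $D^{-1/4}$ to spare.

Finally, all these sources have $\rho|\na E|$ bounded like $|E|$. On the target $\|B\|_{L^\infty}^2/\rho\lesssim\beta^2\ep W^{-1}\Pi$, so they contribute $o(1)$ times the bound in \eqref{out} to \eqref{Fprop}. Lemma \ref{row} gives the conclusions.

{\bf Step 3.} Used combs.

When a comb of the cascade becomes used, $|B|^2\le D^{-1+C\ka}$ on it. Its distance from $z$ is then at least a constant times the radius of its target, and its distance from any other target is at least a constant times the radius of that target. By (A4), lengths change afterwards by a factor at most $(\nu/N)^{1/2+C\eta}$. Up to the factor $\nu^{C\eta}$, this is the rate at which the radius of a target decreases before its activation. Once $\log D$ further levels have been activated after its own, the comb lies in the region of (A3), and the remaining distortion is at most $e^{Ca_j}$ with a comparable index $j$. Hence at all later times
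\[
|B|^2\le D^{-3/2+C\ka}\min(\nu,D).
\]
The same argument, applied near a target with parameter $D'$, shows that the comb stays at a distance at least $D'^{-C\ka}$ times the radius of that target. The bound for $F$ remains polynomial in $D$. So \eqref{log} gives $\|\na U\|_{L^\infty}\le D^{-4/3}\min(\nu,D)$, and \eqref{U} gives the corresponding bound for $\rho\na^2U$ on the targets. This proves (e).

The used comb of an auxiliary level passes through the next turn. The same argument gives $\|\na U\|_{L^\infty}\le\La^{-2/3}/\nu_{n+1}$ until that turn. Afterwards it gives $\La^{-2/3}$, because the comb enters the region of (A3) before $\nu_{n+1}=\La^{2\ka}$. Its distances from the targets lose only $\La^{C\ka}$. This is negligible for the early levels and the turning block, and for the deeper groups it only enters $M$.
\end{proof}

\section{The strain at the center}\label{sec:strain}

Let $\mathsf N(\phi)$ be the symmetric traceless matrix with eigenvalue $1$ in the direction $\phi$. We identify $m\mathsf N(\phi)$ with $me^{2i\phi}$. By \eqref{U}, a small piece of field with energy $\mathcal E$, located at the distance $\rho$ from $z$ in the direction $\phi$ and pointing at $z$, contributes $\mathcal E\mathsf N(\phi)/(4\pi\rho^2)$ to $M$.

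\subsection{The cascade}

\begin{proposition}\label{cascade}
Suppose that, from the start of the $n$-th cascade on, everything outside it contributes $\f12\sR_n\mathsf N(\phi_0)+O(\sR_n/a)$ to $M$. Suppose also that $\mathbf a_2$ has the direction $\phi_0+O(1/a)$ at the start. As long as $|\xi|\le3\eta$, the assumptions {\rm(A2)--(A4)} hold with improved constants, and for $D_j\le\nu\le D_{j+1}$
\begin{equation}\label{xi}
\dot\nu/\nu=2|\omega|+O(R_j/a_j),\qquad\dot\xi=2|\omega|\xi+O(R_j/a_j),\qquad|\omega|\sim R_j .
\end{equation}
After the last activation, the contribution to $M$ of the cascade and of everything outside it is $\omega+O(|\omega|/a')$, where $|\dot\omega|\lesssim|\omega|^2/a'$. Its axis is within $O(1/a')$ of the direction of $\mathbf a_2$.
\end{proposition}

\begin{proof}
{\bf Step 1.} An activated target becomes a needle.

At its activation, the target $k$ occupies approximately the square $[1,2]^2\rho_k$, where $\rho_k=w_k\sqrt{D_k}$. By Proposition \ref{second}, $|B|^2\lesssim\mu_k$ and $\|F\|_{L^p}\lesssim\mu_k\rho_k^{2/p-1}$. The component of $B$ along $\mathbf a_2$ has energy $\sim\mu_k\rho_k^2$, and the other component is $o(\sqrt{\mu_k})$.

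Let $M_k$ be the contribution to $M$ of everything outside the cascade, of the targets $i<k$, and of the used combs $i<k-\log D_k$. By (A3), \eqref{tr}, \eqref{strip} and \eqref{far}, on the target and for all later times,
\[
|\na u-M_k|\le e^{Ca_k}R_k\big(\delta_k+\varrho_k+D_k^{-1/4}\big).
\]
The remaining time is $O(a_k/R_k)$. So, up to errors much smaller than $1/a_k$, the target is transported by the linear flow of $M_k$.

Let $\phi_k$ be the direction of $\mathbf a_2$, continued by this linear flow after the activation of $k$. Let $e^{u_k}$ be its stretching since the activation. In the frame rotating with $\phi_k$ the linear flow is triangular. Step 2 shows that its shear is $O(1/a_k)$ times its rate of strain. So the target stays on one side of the contracted direction, and it approaches the ray $\phi_k$, as does its field, at the rate $e^{-2u_k}$. Its contribution to $M$ is therefore
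\begin{equation}\label{needle}
m_k\mathsf N(\phi_k)+O\big(\mu_ke^{-2u_k}+\mu_k/a_k\big),\qquad m_k\sim\mu_k,
\end{equation}
with a constant $m_k$.

{\bf Step 2.} The needles stay aligned.

Put $\omega_i=\f12\sR_ne^{2i\phi_0}+\sum_{k<i}m_ke^{2i\phi_k}=|\omega_i|e^{2i\bar\phi_i}$, where in the exponents $i=\sqrt{-1}$ and the sum runs over the activated targets. After the activation of the level $i$, we have $u_k\gtrsim\min(a_k,\log(D_i/D_k))$ for $k<i$. Summing the errors in \eqref{needle} gives
\begin{equation}\label{Mi}
M_i=\omega_i+O(R_i/a_i).
\end{equation}
By (a)--(f) in Proposition \ref{second}, the objects which are not yet activated add only $O(R_i/a_i)$. So \eqref{Mi} also describes the flow at $z$ just before the activation of $i$. Put $d_i=\phi_i-\bar\phi_i$. Then
\[
\dot\phi_i=-|\omega_i|\sin2d_i+O(R_i/a_i).
\]
We claim that $|d_i|\le K_1/a_i$ for a large absolute constant $K_1$. As long as this holds, $|\omega_{k+1}|-|\omega_k|\ge(1-o(1))m_k$. Hence $|\omega_i|\sim R_i$ and
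\[
\sum_{k<i}m_k|\omega_k|^{1-\ka}\le\f{1+o(1)}{2-\ka}|\omega_i|^{2-\ka}.
\]
Since $a_i/a_k\le(R_i/R_k)^\ka\le1.1(|\omega_i|/|\omega_k|)^\ka$, we obtain
\begin{equation}\label{mean}
\f{|\dot\omega_i|}{2|\omega_i|}\le\f1{|\omega_i|}\sum_{k<i}m_k|\dot\phi_k|\le1.2\,|\omega_i|\f{K_1}{a_i}+\f{CR_i}{a_i}.
\end{equation}
This bounds $|\dot{\bar\phi}_i|$. When $|d_i|=K_1/a_i$, the restoring term is at least $1.9|\omega_i|K_1/a_i$, so $|d_i|$ decreases. At the activation of $i$ we have $\phi_{i+1}=\phi_i$. Adding the new needle reduces $|d|$ by a factor $1-c\mu_i/R_i$, while $K_1/a_i$ decreases only by a factor $1-C\ka\mu_i/R_i$. The claim follows.

{\bf Step 3.} Conclusion.

The flow at $z$ is a pure strain along $\mathbf a_2$, up to an error $O(R_j/a_j)$. This gives \eqref{xi} and (A2). The remaining time is a constant times $\sum_{k\ge j}\delta_k/R_k\lesssim a_j/R_j$, plus the time after the end of the cascade. The latter is $O(a'/\sR_{n+1})$, since $a'$ is chosen after the duration of a turn. At a point other than $z$, the outer needles give a partial sum $\omega_i$. By \eqref{self} and Steps 1 and 3 of Proposition \ref{second}, everything else gives $O(R_i/a_i)$. This proves (A3) and (A4). The last assertion follows from \eqref{Mi} and \eqref{mean}.
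\end{proof}

\subsection{The turning block}
Put $H_+=\log(2D_0)+C_0a$, with $C_0$ so large that, by (A3), the whole construction ends before $\tau=H_+$. Let $\sigma_n\in[-1,1]$ be a parameter.

\begin{proposition}\label{turn}
There are a constant $H_-$, finitely many points $y^k$, and masses $\mathfrak m_k(\sigma_n)>0$ with the following property. Let the $k$-th stress of the block lie in a small rectangle around $\ell_ky^k$, where $\ell_k$ is its scale. Suppose that at the time $t_n$:
\begin{itemize}
\item[(i)] the value of $\xi$ for $A^\circ$ is $O(1/a')$;
\item[(ii)] the value of $|\dot\nu|/\nu$ for $A^\circ$ is $\sR_n(1+O(1/a'))$;
\item[(iii)] the $k$-th stress has $\int b_1^2=\mathfrak m_k\sR_n\ell_k^2(1+O(1/a'))$.
\end{itemize}
Then {\rm(A1)}, {\rm(A2)} and {\rm(A4)} hold, with improved constants, until the $n$-th cascade starts. At that time the hypotheses of Proposition \ref{cascade} hold, and $\xi=2\eta\sigma_n+o(\eta)$.
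\end{proposition}

\begin{proof}
We use the time $\tau$ and the coordinates of the turn. For a unimodular matrix $\mathcal A$, let $\mathcal S_y(\mathcal A)$ be the gradient at $z$ of the velocity \eqref{U} produced by the point stress $\mathcal A\mathbf e_1\otimes\mathcal A\mathbf e_1$ located at $\mathcal Ay$. The ideal outer flow is $\mathcal A=\diag(\lambda^{1/2},\lambda^{-1/2})$, with $\lambda=2e^\tau$.

{\bf Step 1.} The Liouville equation.

For such a diagonal matrix, \eqref{U} gives $(\mathcal S_y)_{11}=\lambda\cos4\phi/(4\pi|\mathcal Ay|^2)$, where $\phi$ is the polar angle of $\mathcal Ay$. Distribute mass with density $\pi\mathcal L$ on the segment $y_1=1$, $|y_2|\le\mathcal L$. The total contribution is diagonal, and its first entry is
\[
\f{\mathcal L\lambda}8\sin\Big(4\arctan\f{\mathcal L}\lambda\Big)\longrightarrow-\f{\lambda^2}2\qquad(\mathcal L\to\infty).
\]
Suppose that we add such contributions continuously, each evaluated on the flow produced by the preceding ones, and let $\mu$ be the amount added. Then
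\[
\p_\mu\p_\tau\log\lambda=-\lambda^2,\qquad\text{whose solution is}\qquad\lambda=\f{2e^\tau}{1+2\mu e^{2\tau}}.
\]
At $\mu=\f12$ we get $\lambda=1/\cosh\tau$, which is the required path.

We regard this as an ordinary differential equation in $\mu$ for the perturbation of the velocity gradient. It is posed in the space of diagonal matrices which are $O(e^{\tau/2})$ on $(-\infty,H_+]$. We take $\mathcal L$ large and remove the part $|y_2|\le y_0$ of the segment, which causes an error $O(\mathcal L\sqrt{\lambda y_0})$. We then replace the rest by finitely many symmetric pairs of points. The solution changes as little as we please.

For this finite set of points $\mathcal S_y=O(e^{2\tau})$. The equation is therefore locally Lipschitz in the space of all traceless matrices which are $O(e^{3\tau/2})$. In this space the deformation is well defined from $\tau=-\infty$ on, because conjugation by the outer flow costs only $e^{-\tau}$.

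{\bf Step 2.} The parameter $\sigma_n$.

Continue with masses $\mu_1(2\mp\sigma_n)$ at the points $(\pm1,1)$. They change the deformation by a factor $G$ on the right. Their contributions to $\mathcal A^{-1}\mathcal S_y\mathcal A$ are $O(1/\nu+\mu_1)$, so $G=I+O(\mu_1)$ if $\mu_1H_+\ll1$. For a unit mass at $(\pm1,1)$ the lower left entry is, to leading order,
\[
\p_1v_2=\pm\f1{2\pi}\f{1-3\nu^2}{(1+\nu^2)^3},\qquad\nu=\cosh\tau .
\]
So after the turn $G_{21}=c\mu_1\sigma_n+o(\mu_1)$, with an absolute $c>0$. Since $\xi=\nu G_{21}G_{22}+G_{11}G_{12}/\nu$, we take $\mu_1=2\eta/(cD_0)$. Then $|\xi|\le2\eta+o(\eta)$ for $\nu\le D_0$, and $\xi=2\eta\sigma_n+o(\eta)$ when $\nu=D_0$ in the outward phase. The velocity gradient changes only by $O(\mu_1)$.

{\bf Step 3.} Realization by finitely many stresses.

Replace the equation in $\mu$ by an Euler scheme with small steps, in which each step uses one point $y^k$ and one mass $\mathfrak m_k$. The scheme converges, and it is stable under small relative errors in the steps and under a small error in the outer flow.

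Because of the gaps between the groups, the $k$-th stress is carried by the linear flow of the preceding ones, and by its own velocity. It satisfies \eqref{out} at the time $s_n$. By \eqref{tr} and \eqref{strip}, its own velocity causes a relative error at most $C\mathfrak m_k$, where $C$ does not depend on the step size. Before $t_n$ the contribution of the block to $M$ is $O(\nu^{-2})$, and it changes the deformation by $O(e^{-H_-})$. The used combs are negligible.

We choose first the relative size of the rectangles, then $H_-$, and then the step size. Finally we choose $a'$. By (i), (ii) and the last assertion of Proposition \ref{cascade}, the true outer flow is then as close to the ideal one on $[-H_-,H_+]$ as we please. Thus the flow produced by the block and everything outside it has the properties of Steps 1 and 2, with errors $o(\mu_1)$. Its gradient is $\f12\sR_n\tanh\tau\,\mathsf N(\phi_0)+O(\mu_1\sR_n)$.

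{\bf Step 4.} The deeper groups.

They multiply the deformation on the right by a matrix $G'$, with $G'(s_n)=I$. By \eqref{U}, a source contributes $O(g')$ to the diagonal of $G'^{-1}\dot G'$. It contributes $O(g'\min(\nu,\Theta'))$ to the entry $12$, and $O(g'/\max(\nu,\Theta'))$ to the entry $21$. Insert the list (a)--(f) from Proposition \ref{second}, up to the time when $\nu=D_0$ in the outward phase. We obtain $G'-I=O(D_0^{-\gamma/5})+O(1/a)$. The entry $21$ is $O(1/(aD_0))$, and its largest part comes from (c). In the inward phase this entry is $o(\eta/\nu)$. Hence $\xi$ changes by $o(\eta)$, and $\nu$ by a factor $1+o(\eta)$. The proposition follows.
\end{proof}

\section{Local well-posedness and the end of the proof}\label{sec:local}

Let $2<p_0<\infty$. A \emph{strong solution} on $[0,T]$ is a solution of finite energy with
\[
u\in L^{p_0}(0,T;W^{2,p_0})\cap W^{1,p_0}(0,T;L^{p_0}),\qquad B-\mathbf e\in C([0,T];W^{1,p_0}).
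\]
The following local theory is standard. For compactly supported, divergence free $u_0\in W^{2,p_0}$ and $b_0\in W^{1,p_0}$ there is a unique maximal strong solution. It depends continuously on smooth data, and it continues as long as $\int\|\na u\|_{L^\infty}dt$ is finite. Indeed, one iterates maximal regularity for the Stokes system \cite{GS} and the transport estimate
\[
\f d{dt}\|\na B\|_{L^{p_0}}\lesssim\|\na u\|_{L^\infty}\|\na B\|_{L^{p_0}}+\|B\|_{L^\infty}\|\na^2u\|_{L^{p_0}}.
\]
If $(u',B')$ is another solution, the energy method gives
\begin{equation}\label{ws}
\|(u-u',B-B')(t)\|_{L^2}\le C\|(u-u',B-B')(0)\|_{L^2}.
\end{equation}
Here $C$ depends only on the norms of $\na u$ in $L^1_tL^\infty$ and of $\na B$ in $L^\infty_tL^{p_0}$. We take $p_0$ so close to $2$ that $H^s\subset W^{1,p_0}$.

The parameters are selected by the following form of the Poincar\'e--Miranda theorem.

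\begin{lemma}\label{PM}
Let $\mathcal O_1=[-1,1]^d$. For $1\le i\le d$, let $g_i$ be continuous on $\mathcal O_i$, and put $\mathcal O_{i+1}=\{\mathbf x\in\mathcal O_i:|g_i|<1\}$. Suppose that $\pm g_i\ge0$ on $\mathcal O_i\cap\{\mathbf x_i=\pm1\}$. Then the $g_i$ have a common zero.
\end{lemma}
\begin{proof}
Put $\chi_i=\prod_{k<i}(1-2|g_k|)_+$, extended by zero. The functions $\chi_ig_i+(1-\chi_i)\mathbf x_i$ are continuous on the cube and have the same signs on its faces. By the Poincar\'e--Miranda theorem they have a common zero. At this point $\chi_i=1$ and $g_i=0$, by induction on $i$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}

{\bf Step 1.} Finite truncations.

Fix $n_*$, and keep only the cascades and turning blocks with index less than $n_*$. The data are then smooth. The parameters, in the order in which we use them, are
\[
\sigma_0;\qquad\sR_1,\ \text{the amplitudes $\beta^2$ for the first block},\ \sigma_1;\qquad\sR_2,\ \dots;\qquad\dots,\ \sigma_{n_*-1}.
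\]
Here $\sigma_0$ determines $A(0)$, which is a shear with $\xi_0(0)=2\eta\sigma_0$. Each rate and each amplitude ranges over a fixed interval around its nominal value. The estimates above are uniform on the resulting box.

To $\sigma_n$ we associate $a'\xi_n$, evaluated at $t_{n+1}$ or at the first time during the cascade when $|\xi_n|=3\eta$, whichever comes first. By \eqref{xi} such an exit is transversal, so this function is continuous. If $\sigma_n=\pm1$, then $\xi_n$ starts near $\pm2\eta$, by Proposition \ref{turn}, and $\pm\xi_n$ increases. So the sign condition holds.

To $\sR_n$ and to each amplitude we associate $a'$ times the relative error in condition (ii), respectively (iii), of Proposition \ref{turn}. The sign conditions hold if the intervals are wide enough. This follows from $|\omega|\sim R_j$ in \eqref{xi}, and from the upper and lower bounds in Proposition \ref{second}.

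Suppose that all the preceding functions have modulus less than $1$. Then Propositions \ref{dormant}, \ref{first}, \ref{second}, \ref{cascade} and \ref{turn} close the bootstrap up to the time at which the next function is evaluated. In particular $\na u$ is bounded and the solution exists until then. Lemma \ref{PM} provides parameters for which the solution passes through all the cascades with index less than $n_*$. By (A3) this takes a time at most $Ca'/\sR_0$, which is less than the time $T_0$ of Lemma \ref{rem}.

{\bf Step 2.} The limit.

Let $n_*\to\infty$ along a subsequence on which every parameter converges. By \eqref{cost} the fields $B_0-\mathbf e$ converge in $H^s$ to a compactly supported field $b_0$. By \eqref{u0} the velocities converge in $H^{s+1}$ to a compactly supported $u_0$.

Suppose that the strong solution $(u,B)$ with these data exists on $[0,T_0]$. Fix a level $j$ of some cascade. In every sufficiently long truncation it is activated before $T_0$. At that time its field has squared $L^2$ norm at least $c\mu_j\rho_j^2$, on a set of area at most $C\rho_j^2$. The number $\rho_j$ does not depend on the truncation, and $\mu_j$ converges. So \eqref{ws} gives
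\[
\sup_{t\le T_0}\|B(t)\|_{L^\infty}^2\gtrsim\mu_j .
\]
For the first level of the $n$-th cascade, $\mu_0=\delta\sR_n/a\to\infty$. This is a contradiction. Hence $T^*\le T_0$, and the continuation criterion gives $\int_0^{T^*}\|\na u\|_{L^\infty}dt=\infty$.

{\bf Step 3.} Small data.

Let $\mathbf e=0$. The $L^2$ norm of the data tends to zero as $\La_0\to\infty$. The scaling $(u,B)\mapsto\lambda(u,B)(\lambda^2t,\lambda x)$ preserves \eqref{MHD}, the domain and the $L^2$ norm. As $\lambda\to0$ it makes the homogeneous Sobolev norms of positive order tend to zero. This completes the proof of Theorem \ref{main}.\hfill$\square$

\end{document}
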